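\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\numberwithin{equation}{section}

\def\a{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\d{\delta}
\def\k{\kappa}
\def\o{\omega}
\def\sA{\mathcal A}
\def\sC{\mathcal C}
\def\sM{\mathcal M}
\def\sN{\mathcal N}
\def\sP{\mathcal P}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fd{\mathfrak d}
\def\sbs{\subset}
\def\stm{\setminus}
\def\shr{\operatorname{shr}}
\def\norm#1{\left\Vert#1\right\Vert}

\begin{document}

\title[Real-valued measurable cardinals and random reals]
{Real-valued measurable cardinals, random reals, and sequentially
continuous representations}
\author{Claude}
\date{Autonomous unpublished manuscript}


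\keywords{Real-valued measurable cardinal, dominating number, random real,
shrinking number, locally compact group, sequential continuity}

\thanks{{\it 2020 Mathematics Subject Classification.}
Primary 03E55; secondary 03E17, 28E15, 22D10, 22A05.}

\begin{abstract}
D.~H.~Fremlin asked whether a real-valued measurable cardinal can be smaller
than the dominating number $\fd$. We prove in ZFC that it cannot. Thus, if
$\fd=\fc$, Lebesgue measure has no $\sigma$-additive extension to all sets of
reals. The reason is a compactness theorem. Suppose $\k$ carries a
$\k$-additive probability that vanishes on points, and $\sC$ is a subfamily,
of any size, of a $\sigma$-algebra with fewer than $\k$ generators. Then either
fewer than $\k$ members of $\sC$ cover the space, or some $\k$-additive
probability vanishes on all members of $\sC$. The same method gives a
converse to Solovay's consistency theorem: $\k$ is measurable in an inner
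model over which every real is random with respect to some measure. We
answer two further questions of Fremlin, on small sets of positive outer
measure. Finally, a locally compact group has a discontinuous sequentially
continuous unitary representation if and only if its local weight is
real-valued measurable.
\end{abstract}

\maketitle

\section{Introduction}

In 1929 S.~Banach and K.~Kuratowski \cite{BK} deduced from the continuum
hypothesis that Lebesgue measure cannot be extended to all sets of reals.
Their proof rests on the growth of functions in $\o^\o$, and one may ask
whether the following is true without any hypothesis:
\begin{quote}
(D) {\it the dominating number $\fd$ is smaller than every real-valued
measurable cardinal.}
\end{quote}
In an equivalent form this is a question of D.~H.~Fremlin \cite[544Z]{F2}.
Recall that $\fd$ is the least number of compact sets that cover $\o^\o$.
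We prove (D) in Corollary~\ref{c:d}, as a special case of a compactness
theorem for real-valued measurable cardinals (Theorem~\ref{t:cover}).

A {\it probability} is a $\sigma$-additive measure of total mass~1, and $P(X)$
is the power set of $X$.

\begin{definition}
A cardinal $\tau$ is {\it real-valued measurable} if some probability on
$P(\tau)$ vanishes on points. It is {\it Ulam-measurable} if this
probability can be chosen two-valued. A probability on $P(X)$ is
{\it $\k$-additive} if every union of fewer than $\k$ null sets is null.
A {\it witnessing probability} on an uncountable cardinal $\k$ is a
$\k$-additive probability on $P(\k)$ that vanishes on points.
\end{definition}

The first two terms are used as in \cite{Us}, so both properties pass to
larger cardinals. Throughout the paper $\k$ is a cardinal with a witnessing
probability $\mu$. The following facts go back to Ulam \cite{Ul}; see
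\cite{F1}. The least real-valued measurable cardinal has a witnessing
probability. Every such $\k$ is a regular limit cardinal, and either $\k$ is
measurable or $\k\le\fc$. In the second case $\k$ is called {\it atomlessly
measurable}. Lebesgue measure extends to all sets of reals if and only if an
atomlessly measurable cardinal exists.

Solovay \cite{S} obtained atomlessly measurable cardinals by adding random
reals to a model with a measurable cardinal. Much of the later theory asks
which features of his model follow from the mere existence of such a
cardinal. This cannot be read off from his construction, since Gitik and
Shelah \cite{GS2} found a different one. Besides (D), Fremlin's list
\cite[544Z]{F2} asks about the following two assertions, for atomlessly
measurable $\k$.

\smallskip
(S) {\it There is a cardinal $\theta<\k$ such that every non-null set of
reals has a non-null subset of cardinality $\le\theta$.}

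\smallskip
(N) {\it The group $2^\k$ has a subset of cardinality $\o_1$ which is not null
for the Haar measure.}
\smallskip

\noindent
The least $\theta$ with the property in (S) is the shrinking number
$\shr(\sN)$. The closest results known to us are collected in
\cite[\S544]{F2}. One has $\fb<\k$ and $\operatorname{cf}\fd\ne\k$, which leaves
open the case $\k<\fd$. Kunen's Fubini theorem implies that a non-null set of
cardinality exactly $\k$ has a smaller non-null subset. The analogue of (N)
holds for $2^\d$ when $\o\le\d<\k$. We prove (S) in Theorem~\ref{t:shr} and (N)
in Theorem~\ref{t:non}.

The three answers come from two general theorems. The first one is
Theorem~\ref{t:cover}:

\smallskip
(C) {\it Let $\sC$ be a subfamily of a $\sigma$-algebra on $X$ with fewer than
$\k$ generators. If $X$ is not covered by fewer than $\k$ members of $\sC$,
then some $\k$-additive probability on $P(X)$ vanishes on all members of
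$\sC$.}
\smallskip

\noindent
This is immediate when $|\sC|\le\k$. The point is that $\sC$ may be larger,
as is the family of all compact subsets of $\o^\o$ when $\k<\fc$. The second
one is Theorem~\ref{t:random}:

\smallskip
(R) {\it For every infinite cardinal $\d<\k$ there is an inner model $W$ in
which $\k$ is measurable, such that every point of $2^\d$ is random over $W$
with respect to some probability in $W$.}
\smallskip

\noindent
In particular, every real is generic over $W$ for a measure algebra. So,
however an atomlessly measurable cardinal was obtained, the individual reals
arise from a single inner model in the way they do in Solovay's
construction.

We came to these problems from V.~V.~Uspenskij's study \cite{Us} of
sequentially continuous homomorphisms. Let $G$ be a locally compact group of
local weight $\tau$. By \cite{V} and \cite[Theorem~3.16]{Us}, there is a
discontinuous sequentially continuous homomorphism from $G$ to a locally
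compact group if and only if $\tau$ is Ulam-measurable. If arbitrary
topological groups are allowed as targets, the condition is that $\tau$ be
{\it $g$-sequential} \cite[Theorem~3.14]{Us}: some non-zero sequentially
continuous submeasure on $P(\tau)$ vanishes on points. Real-valued measurable
cardinals lie between these two classes, and we show that they correspond to
unitary groups as targets (Theorem~\ref{t:unitary}). Martin's Axiom makes the
three classes equal \cite{ACh}. By (D), the much weaker hypothesis $\fd=\fc$
already makes every real-valued measurable cardinal Ulam-measurable.

Section~2 contains the proofs of (C), (D) and (S). The new ingredient is
Proposition~\ref{p:few}: a set of cardinality $<\k$ cannot have positive outer
measure for $\k$ mutually singular probabilities. In Section~3 we combine it
with Solovay's inner model to prove (R), and we deduce (N). Section~4 deals
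with unitary representations.

\section{The dominating number is not real-valued measurable}

Up to Theorem~\ref{t:cover}, $X$ is a set and $\Sigma$ is a $\sigma$-algebra on
$X$ generated by fewer than $\k$ sets. Let $m$ be a probability on $\Sigma$. A
subset of $X$ is {\it $m$-negligible} if it is contained in an $m$-null member
of $\Sigma$. The {\it law} of a sequence $(x_\a)_{\a<\k}$ in $X$ is the
probability $E\mapsto\mu\{\a:x_\a\in E\}$ on $\Sigma$.

The first proposition is a special case of Kunen's Fubini theorem
\cite[543C]{F2}, and the second is a standard use of it. We include the short
proofs.

\begin{proposition}
\label{p:fubini}
Let $m$ be a probability on $\Sigma$, and let $S_\a$, $\a<\k$, be
$m$-negligible sets. There is $Z\in\Sigma$ such that $m(Z)=0$ and
$\mu\{\a:x\in S_\a\}=0$ for every $x\in X\stm Z$.
\end{proposition}

\begin{proof}
Let $\sA$ be an algebra of cardinality $<\k$ that generates $\Sigma$. For each
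$\a$ choose sets $E_{\a,n}\in\sA$, $n\in\o$, so that
$\sum_n m(E_{\a,n})<\infty$ and every point of $S_\a$ lies in $E_{\a,n}$ for
infinitely many $n$. For fixed $n$ the map $\a\mapsto E_{\a,n}$ has fewer than
$\k$ fibers. The union of its null fibers is null, and only countably many
fibers are not null. Hence there is $Y\sbs\k$ with $\mu(Y)=1$ on which each of
these maps takes countably many values. It follows that the set
$$
T=\{(\a,x)\in Y\times X: x\in E_{\a,n}\text{ for infinitely many }n\}
$$
belongs to the product $\sigma$-algebra $P(\k)\otimes\Sigma$. Its section over
each $\a$ is $m$-null. By Fubini's theorem, the set
$Z=\{x:\mu\{\a:(\a,x)\in T\}>0\}$ is as required.
\end{proof}

\begin{proposition}
\label{p:segment}
Let $m$ be the law of a sequence $(x_\a)_{\a<\k}$. Then for some $\be<\k$ the
set $\{x_\a:\a<\be\}$ is not $m$-negligible.
\end{proposition}

\begin{proof}
Otherwise apply Proposition~\ref{p:fubini} to the sets
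$S_\be=\{x_\a:\a<\be\}$. Each $x_\a$ belongs to $S_\be$ for all $\be>\a$, so it
belongs to $Z$. Then $m(Z)=1$ by the definition of $m$, a contradiction.
\end{proof}

\begin{proposition}
\label{p:few}
Let $m_\a$, $\a<\k$, be pairwise singular probabilities on $\Sigma$, and let
$A\sbs X$ have cardinality $<\k$. Then $A$ is $m_\a$-negligible for
$\mu$-almost all $\a$.
\end{proposition}

\begin{proof}
Every function on $\k$ is $\mu$-measurable, so the formula
$$
m(E)=\int m_\a(E)\,d\mu(\a)
$$
defines a probability on $\Sigma$. Let $f_\a$ be the density of the part of
$m_\a$ that is absolutely continuous with respect to $m$. For $\a\ne\be$ we
have $f_\a f_\be=0$ $m$-almost everywhere. Hence only countably many of the
sets $\{f_\a>0\}$ have positive $m$-measure. For every other $\a$ the measure
$m_\a$ is singular to $m$, and we pick $S_\a\in\Sigma$ with $m_\a(S_\a)=1$ and
$m(S_\a)=0$. For the countably many exceptional $\a$ put $S_\a=\emptyset$.

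Let $Z$ be given by Proposition~\ref{p:fubini}. Each of the following holds
for $\mu$-almost all $\a$:
$$
m_\a(S_\a)=1,\qquad m_\a(Z)=0,\qquad S_\a\cap(A\stm Z)=\emptyset .
$$
The second equality follows from $m(Z)=0$. The third follows from the choice
of $Z$, since $|A|<\k$ and $\mu$ is $\k$-additive. When all three hold, $A$ is
contained in the $m_\a$-null set $Z\cup(X\stm S_\a)$.
\end{proof}

Together these propositions allow us to predict, at a bounded stage of a
recursion of length $\k$, a part of the law of the whole sequence.

\begin{proposition}
\label{p:predict}
Let $\sP$ be a set of probabilities on $\Sigma$. One can assign to every
$A\sbs X$ with $|A|<\k$ a set $\sM(A)\sbs\sP$ with $|\sM(A)|<\k$ so that the
following holds. If the law $m$ of a sequence $(x_\a)_{\a<\k}$ belongs to
$\sP$, then there are $\be<\k$ and $m'\in\sM(\{x_\a:\a<\be\})$ such that $m$
and $m'$ are not mutually singular.
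\end{proposition}

\begin{proof}
Among the members of $\sP$ for which $A$ is not negligible, choose a maximal
pairwise singular family $\sM(A)$. Proposition~\ref{p:few} gives
$|\sM(A)|<\k$. For a given sequence take $\be$ from
Proposition~\ref{p:segment}. The required $m'$ exists by maximality.
\end{proof}

\begin{theorem}
\label{t:cover}
Let $\k$ be a cardinal with a witnessing probability, and let $\Sigma$ be a
$\sigma$-algebra on $X$ with fewer than $\k$ generators. For every family
$\sC\sbs\Sigma$ the following are equivalent:
\begin{enumerate}
\item no subfamily of $\sC$ of cardinality $<\k$ covers $X$;
\item some $\k$-additive probability on $P(X)$ vanishes on every member
of~$\sC$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (1). Suppose that (1) holds and (2) fails. Let $\sP$
consist of the restrictions to $\Sigma$ of all $\k$-additive probabilities on
$P(X)$, and let $\sM$ be as in Proposition~\ref{p:predict}.

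For $m\in\sP$, let $C(m)$ be a union of countably many members of $\sC$ whose
$m$-measure is as large as possible. Then $m(C\stm C(m))=0$ for all $C\in\sC$.
We must have $m(C(m))=1$. Otherwise we could take a $\k$-additive extension of
$m$ to $P(X)$, condition it on $X\stm C(m)$, and obtain (2).

Choose points $x_\a\in X$, $\a<\k$, by recursion. Writing
$A_\be=\{x_\ga:\ga<\be\}$, we require that
\begin{equation}
\label{e:avoid}
x_\a\notin C(m')\quad\text{for all }\be\le\a\text{ and all }m'\in\sM(A_\be).
\end{equation}
Since $\k$ is regular, this asks us to avoid fewer than $\k$ members of $\sC$,
which is possible by (1).

The law $m$ of this sequence belongs to $\sP$, because the image of $\mu$ is a
$\k$-additive probability on $P(X)$. So there are $\be<\k$ and
$m'\in\sM(A_\be)$ such that $m$ and $m'$ are not mutually singular. Since
$m'(C(m'))=1$, it follows that $m(C(m'))>0$. But by \eqref{e:avoid} the point
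$x_\a$ can lie in $C(m')$ only for $\a<\be$, so $m(C(m'))=0$. This is a
contradiction.
\end{proof}

Among uncountable cardinals $\k\le\fc$, the equivalence in
Theorem~\ref{t:cover} characterizes the atomlessly measurable ones. To see
this, let $X$ be a set of reals of cardinality $\k$, let $\Sigma$ be its Borel
$\sigma$-algebra, and let $\sC$ be the family of singletons.

\begin{corollary}
\label{c:d}
Every universally measurable subset of a Polish space is the union of fewer
than $\k$ compact sets. In particular $\fd<\k$. Thus $\fd$ is not real-valued
measurable.
\end{corollary}

\begin{proof}
If $X$ is universally measurable, every Borel probability on $X$ gives
positive mass to some compact subset of $X$. So condition (2) of
Theorem~\ref{t:cover} fails for the family of compact subsets of $X$, and hence
so does (1). For $X=\o^\o$ we get $\fd<\k$. For the last assertion take for
$\k$ the least real-valued measurable cardinal, if there is one.
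\end{proof}

\begin{corollary}
\label{c:dc}
If $\fd=\fc$, then every real-valued measurable cardinal is Ulam-measurable,
and Lebesgue measure has no $\sigma$-additive extension to all sets of reals.
\qed
\end{corollary}

We turn to (S). We regard reals as points of $2^\o$ with the Haar measure
$\lambda$. In a fixed recursive way, let the points $z\in2^\o$ code all
sequences $(C_n)$ of clopen subsets of $2^\o$. If $z$ codes a sequence with
$\sum_n\lambda(C_n)<\infty$, let $N_z$ be the set of points that lie in $C_n$
for infinitely many $n$. Otherwise let $N_z=\emptyset$. Every $N_z$ is null,
every null set is contained in some $N_z$, and the set $\{(z,y):y\in N_z\}$
is Borel.

\begin{proposition}
\label{p:shr}
Every non-null set $Y\sbs2^\o$ has a non-null subset of cardinality $<\k$.
\end{proposition}

\begin{proof}
Suppose all subsets of $Y$ of cardinality $<\k$ are null. Then $2^\o$ is not
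covered by fewer than $\k$ of the Borel sets $\{z:y\notin N_z\}$, $y\in Y$.
Theorem~\ref{t:cover} gives a Borel probability $m$ on $2^\o$ such that
$m\{z:y\in N_z\}=1$ for every $y\in Y$. By Fubini's theorem,
$m\{z:y\in N_z\}=0$ for $\lambda$-almost all $y$. Hence $Y$ is null.
\end{proof}

To make the bound independent of $Y$ we use three results of Solovay
\cite{S}; see also \cite[Chapter~22]{J} and \cite[\S555]{F2}. First, $\mu$ can
be chosen {\it normal}: every regressive function on a set of positive measure
is constant on a set of positive measure. Second, $\k$ still has a witnessing
probability after forcing with any measure algebra. Third, if $\mu$ is normal
and $\Gamma$ is generic for its measure algebra, then the generic ultrapower is
an elementary embedding $j:V\to M$ into a transitive class of $V[\Gamma]$, we
have $j(\k)>\k$, and $M$ is closed under $\k$-sequences in $V[\Gamma]$.

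\begin{theorem}
\label{t:shr}
$\shr(\sN)<\k$.
\end{theorem}

\begin{proof}
Let $\Gamma$ and $j:V\to M$ be as above. The models $M$ and $V[\Gamma]$ have the
same reals, so they agree on which sets in $M$ are null. Let $Y\in M$ be a
non-null set of reals. Proposition~\ref{p:shr}, applied in $V[\Gamma]$, gives a
sequence in $Y$ of length $<\k$ with non-null range. This sequence belongs to
$M$. Thus $M$ satisfies $\shr(\sN)\le\k<j(\k)$, and the theorem follows by
elementarity.
\end{proof}

\section{Every real is random over a model with a measurable cardinal}

Let $\d$ be an infinite cardinal. Fix a constructible coding of the clopen
subsets of $2^\d$ by ordinals $<\d$. A probability $m$ on the Baire
$\sigma$-algebra of $2^\d$ is determined by its values on clopen sets, and we
identify it with the corresponding function on codes. A {\it test} for $m$ is
a sequence $(C_n)$ of clopen sets with $\sum_n m(C_n)<\infty$. It
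{\it captures} the points that lie in $C_n$ for infinitely many $n$. Both
probabilities and tests are coded, in an absolute way, by subsets of $\d$.

\begin{definition}
Let $W$ be an inner model of ZFC. A point $x\in2^\d$ is {\it $m$-random over
$W$} if $m\in W$ and no test for $m$ that belongs to $W$ captures $x$. The
point is {\it random over $W$} if it is $m$-random over $W$ for some $m$.
\end{definition}

Equivalently, an $m$-random point lies in no $m$-null Baire set coded in $W$.
As in the case of Lebesgue measure, such a point is generic over $W$ for the
measure algebra of $m$. The measure must be allowed to vary: a point of $W$,
for instance, is random for its own point mass.

In this section $\mu$ is normal and $I$ is its null ideal. For $B\sbs\k$ we
write $W(B)$ for the model $L[I,B]$ constructed from the two predicates $I$
and $B$. We use the following facts; see \cite{S}, \cite[Chapter~22]{J} and
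\cite[\S541]{F2}.
\begin{itemize}
\item[(a)] Closed unbounded subsets of $\k$ have measure 1, and so does the
set of regular cardinals below $\k$.
\item[(b)] If $\a<\k$ and $f:[\k]^n\to\a$, then $f$ takes countably many
values on $[H]^n$ for some set $H$ of measure 1.
\item[(c)] (Tarski) If a strongly inaccessible cardinal $\k$ carries a proper
$\k$-complete ideal which contains all singletons and is $\theta$-saturated for
some $\theta<\k$, then $\k$ is measurable.
\end{itemize}
The next lemma is the argument of Silver and Solovay for $L[I]$, carried out
with a parameter.

\begin{lemma}
\label{l:inner}
Let $\d<\k$ be an infinite cardinal.
\begin{enumerate}
\item If $\a$ is regular, $\d<\a<\k$ and $B\sbs\a$, then every subset of $\d$
in $W(B)$ belongs to $W(B\cap\ga)$ for some $\ga<\a$.
\item If $B$ is bounded in $\k$, then $W(B)$ contains fewer than $\k$ subsets
of $\d$, and $\k$ is measurable in $W(B)$.
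\end{enumerate}
\end{lemma}

\begin{proof}
Let $\a$ and $B$ be as in (1), and let $p\in W(B)$. Take a limit ordinal
$\rho>\k$ with $p\in L_\rho[I,B]$. Fix a countable set of Skolem functions for
$(L_\rho[I,B],\in,I,B)$ with constants $\d,\a,\k,p$, closed under composition
and substitution of variables. For each Skolem function $f$ and each finite
tuple $a$ from $\a$, consider the map $t\mapsto f(a,t)$ on increasing tuples
from $\k$, with values outside $\a$ replaced by~0. By (b) and $\k$-additivity,
there is one set $H$ of measure 1 on whose tuples each of these maps has
countable range. Since $\a$ is regular and uncountable, there is $\ga$ with
$\d<\ga<\a$ such that these ranges lie in $\ga$ whenever $a$ is a tuple from
$\ga$. The Skolem hull $Y$ of $\ga\cup H$ then satisfies $Y\cap\a=\ga$.

Let $\pi$ be the transitive collapse of $Y$. We have $\pi(\k)=\k$. On $H$ the
map $\pi$ is one-to-one and $\pi(\xi)\le\xi$, so by normality $\pi(\xi)=\xi$
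for almost all $\xi$. Hence, for every $S\sbs\k$ in $Y$, the sets $S$ and
$\pi(S)$ differ by a null set. Thus $\pi$ preserves the predicate $I$, and it
turns the predicate $B$ into $B\cap\ga$. By condensation,
$\pi[Y]=L_\eta[I,B\cap\ga]$ for some $\eta$. Also $\pi$ fixes every subset of
$\d$ in $Y$. Taking for $p$ a given subset of $\d$, we obtain (1).

To prove (2) we may enlarge $\d$ and assume that $B\sbs\d$. Put $\a=\d^+$; then
$\a<\k$. Suppose $W(B)$ contains more than $\a$ subsets of $\d$. Let
$p=(c_\xi)_{\xi\le\a}$ list the first of them in the canonical well-ordering
of $W(B)$, and form $Y$ as above. Then $c_\a\in\pi[Y]=L_\eta[I,B]$. This level
is an initial segment of the canonical well-ordering, so it contains every
$c_\xi$. Therefore every $c_\xi$ is in $Y$. Since $p\in Y$, we get
$\a\sbs Y$, contrary to $Y\cap\a=\ga$.

This proves the first assertion of (2) for all $\d<\k$, so $\k$ is strongly
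inaccessible in $W(B)$. The ideal $I\cap W(B)$ belongs to $W(B)$. There it is
$\k$-complete and $\theta$-saturated, where $\theta$ is the true $\o_1$. Now
apply (c) in $W(B)$.
\end{proof}

\begin{theorem}
\label{t:random}
Let $\k$ be a cardinal with a witnessing probability, and let $\d<\k$ be an
infinite cardinal. There is an inner model $W$ such that $\k$ is measurable in
$W$ and every point of $2^\d$ is random over $W$.
\end{theorem}

\begin{proof}
We show that $W=W(B)$ works for some bounded $B\sbs\k$. Suppose not. By
Lemma~\ref{l:inner}(2), this means that for every bounded $B$ some point of
$2^\d$ is not random over $W(B)$. The Baire $\sigma$-algebra of $2^\d$ has $\d$
generators. Let $\sM$ be given by Proposition~\ref{p:predict} for the set of
all Baire probabilities.

By recursion on $\a<\k$ we construct a continuous strictly increasing sequence
of ordinals $\ga_\a<\k$, sets $B_\a\sbs\ga_\a$ with $B_\be=B_\a\cap\ga_\be$ for
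$\be<\a$, and points $x_\a\in2^\d$. Start with $\ga_0=0$, and take unions at
limit stages. Given $B_\a$, choose $x_\a$ not random over $W(B_\a)$. Then form
$B_{\a+1}$ by appending to $B_\a$ codes for all members of
$\sM(\{x_\be:\be<\a\})$. There are fewer than $\k$ of them, so $B_{\a+1}$ is
bounded. Put $E=\bigcup_\a B_\a$.

Let $m$ be the law of $(x_\a)_{\a<\k}$. There are $\be<\k$ and
$m'\in\sM(\{x_\a:\a<\be\})$ such that $m$ and $m'$ are not mutually singular.
By the Lebesgue decomposition there is a Baire set $D$ such that $m(D)>0$ and
the restriction of $m$ to $D$ is absolutely continuous with respect to $m'$.
By (a), the set
$$
Y=\{\a<\k:\ \a>\max(\be,\d),\ \a\text{ is regular},\ \ga_\a=\a,\ x_\a\in D\}
$$
has positive measure.

Let $\a\in Y$. Then $B_\a=E\cap\a$ and $m'\in W(E\cap\a)$. Since $x_\a$ is not
random over this model, it is captured by a test $t_\a\in W(E\cap\a)$ for
$m'$. By Lemma~\ref{l:inner}(1), $t_\a\in W(E\cap\ga)$ for some $\ga<\a$. By
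normality the same $\ga$ serves on a subset of $Y$ of positive measure. The
model $W(E\cap\ga)$ contains fewer than $\k$ tests, so $t_\a$ is equal to a
fixed test $t$ on a subset of $Y$ of positive measure.

Let $Z$ be the set of points captured by $t$. Then $m'(Z)=0$ and
$m(Z\cap D)>0$. This contradicts the choice of $D$.
\end{proof}

We now deduce (N). We need a consequence of the theorem of Gitik and Shelah
\cite{GS1}: if $\k$ is atomlessly measurable, then $2^{\o_1}$ is not covered by
fewer than $\k$ Haar null sets \cite[544B]{F2}.

\begin{theorem}
\label{t:non}
Let $\k$ be atomlessly measurable. There are points $s_i\in2^\k$, $i<\o_1$,
such that every Haar null subset of $2^\k$ contains $s_i$ for only countably
many $i$. In particular, $2^\k$ has a non-null subset of cardinality $\o_1$.
\end{theorem}

\begin{proof}
Let $\d=\o_1$, and take $W$ from Theorem~\ref{t:random}. Since $\k$ is
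inaccessible in $W$, fewer than $\k$ Baire subsets of the finite powers of
$2^\d$ are coded in $W$.

We first choose points $y_\be\in2^\d$, $\be<\k$, so that every finite tuple of
them with distinct indices is random over $W$ for the Haar measure. Suppose
this has been done below $\be$. Let $\bar y$ be such an $n$-tuple of earlier
points, where $n\ge0$, and let $Z\sbs(2^\d)^{n+1}$ be a null Baire set coded in
$W$. The tuples over which $Z$ has a non-null section form a null set coded in
$W$, so the section of $Z$ over $\bar y$ is null. Fewer than $\k$ sections
arise in this way, and we choose $y_\be$ outside all of them.

Put $s_i(\be)=y_\be(i)$. A Haar null subset of $2^\k$ is contained in a null
Baire set, and hence in a set of the form
$$
\{s\in2^\k:(s(\be_n))_{n\in\o}\in N_{z_0}\},
$$
where the $\be_n$ are distinct and $z_0\in2^\o$. Here $N_z$ is as in Section~2.
Fix these data. We regard a point of $\Omega=2^\o\times2^{\o\times\d}$ as a real
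$z$ together with a matrix, whose rows lie in $2^\d$ and whose columns $t_i$,
$i<\d$, lie in $2^\o$. Let $p\in\Omega$ consist of $z_0$ and the matrix with
rows $y_{\be_n}$. We must show that $p$ belongs to the set
$\{t_i\in N_z\}$ for only countably many $i$.

The set of coordinates of $\Omega$ is in constructible bijection with $\d$, so
$p$ is $m$-random over $W$ for some Baire probability $m\in W$ on $\Omega$. In
$W$, choose for every $n$ a Haar null Baire set $S_n\sbs(2^\d)^n$ that carries
the singular part of the $m$-distribution of the first $n$ rows. Let $D$ be the
set of points of $\Omega$ whose first $n$ rows lie outside $S_n$ for every $n$.
By the choice of the $y_\be$ we have $p\in D$. Hence $m(D)>0$. Let $m'$ be $m$
conditioned on $D$.

In this paragraph we work in $W$. For each $n$ the $m'$-distribution of the
first $n$ rows has a density with respect to the Haar measure. The density is
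a Baire function, so it depends on countably many coordinates. Choose a
countable $J\sbs\d$ such that all these densities depend only on the columns
with indices in $J$. Then, under $m'$, the entries of the matrix outside these
columns are independent and uniformly distributed. Thus the columns $t_i$,
$i\notin J$, are independent and have distribution $\lambda$. For clopen sets
$C,C'\sbs2^\o$ the functions
$$
\mathbf 1_C(t_i)-\lambda(C),\qquad i\notin J,
$$
are pairwise orthogonal in $L^2(m')$. By Bessel's inequality, all but
countably many of them are orthogonal to $\mathbf 1_{C'}(z)$. There are
countably many pairs $C,C'$. So there is a countable $J'\supset J$ such that
$t_i$ is independent of $z$ for every $i\notin J'$. For such $i$ Fubini's
theorem gives $m'\{t_i\in N_z\}=0$.

For $i\notin J'$ the set $D\cap\{t_i\in N_z\}$ is therefore an $m$-null Baire
set coded in $W$, and it does not contain $p$. Since $p\in D$, the proof is
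complete.
\end{proof}

The model in Theorem~\ref{t:random} depends on $\d$, whereas in Solovay's
construction the ground model serves for all $\d$ at once.

\begin{question}
Is there always a single inner model in which $\k$ is measurable and over
which every bounded subset of $\k$ is random?
\end{question}

Our method also leaves open another question from \cite[544Z]{F2}: whether an
atomlessly measurable cardinal $\k$ yields a Sierpi\'nski set of reals of
cardinality~$\k$.

\section{On sequentially continuous unitary representations}

By a {\it unitary representation} of a topological group we mean any
homomorphism to the unitary group of a Hilbert space. The unitary group carries
the strong operator topology. The {\it local weight} of a group is the least
weight of a neighbourhood of its unity $e$. We use the following results of
\cite{Us}.
\begin{itemize}
\item[(U1)] A locally compact group of uncountable local weight $\tau$
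contains a subspace homeomorphic to $2^\tau$ \cite[Proposition~3.4]{Us}.
\item[(U2)] Let $K$ be a closed subgroup of a locally compact group $G$, and
let $g\in G$. Every sequence in $G/K$ that converges to $gK$ is the image of a
sequence that converges to $g$ \cite[Proposition~3.7]{Us}.
\item[(U3)] Let $K$ be a connected or zero-dimensional compact group of
infinite weight $\tau$. There are closed normal subgroups $K_B$, $B\sbs\tau$,
with three properties: $K_{B\cup C}=K_BK_C$; if the sets $B_n$ decrease to
$\emptyset$, then every neighbourhood of $e$ contains almost all $K_{B_n}$;
and $K/K_B$ is metrizable if $\tau\stm B$ is countable.
\end{itemize}
For zero-dimensional groups (U3) follows from \cite[Proposition~3.11]{Us}. A
connected $K$ is a quotient of a product of $\tau$ compact metrizable groups
\cite[Proposition~3.10]{Us}, and we take for $K_B$ the image of the subproduct
over $B$.

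In \cite{Us} such families of subgroups turn a sequentially continuous
seminorm into a submeasure. We follow that scheme. In a Hilbert space the
resulting set function is submodular, and therefore it dominates a measure.

\begin{proposition}
\label{p:fixed}
Let $K$ be a connected or zero-dimensional compact group whose weight $\tau$
is not real-valued measurable. If $\pi$ is a sequentially continuous unitary
representation of $K$, then every vector $\xi$ is fixed by a closed
$G_\d$ subgroup of $K$.
\end{proposition}

\begin{proof}
We may assume that $\tau$ is uncountable. Let $P_B$ be the orthogonal
projection onto the space of $K_B$-fixed vectors. Since $K_B$ is normal, $P_B$
commutes with $\pi(K)$, and hence with every $P_C$. Thus $P_{B\cup C}=P_BP_C$.
Put $\varphi(B)=\norm{\xi-P_B\xi}^2$. The increment
\begin{equation}
\label{e:incr}
\varphi(B\cup C)-\varphi(B)=\norm{P_B(1-P_C)\xi}^2
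\end{equation}
is non-negative, and it does not increase when $B$ is enlarged.

Suppose the sets $B_n$ decrease to $\emptyset$. By sequential continuity the
numbers $r_n=\sup\{\norm{\pi(g)\xi-\xi}:g\in K_{B_n}\}$ tend to 0. The vector
of least norm in the closed convex hull of $\pi(K_{B_n})\xi$ is
$K_{B_n}$-fixed and lies within $r_n$ of $\xi$. Hence $\varphi(B_n)\to0$. In
particular $\varphi(\emptyset)=0$, and for each $\varepsilon>0$ only finitely
many points $a\in\tau$ satisfy $\varphi(\{a\})>\varepsilon$. So the set
$A=\{a:\varphi(\{a\})=0\}$ has countable complement. It suffices to prove that
$\varphi(A)=0$, for then $\xi$ is fixed by the $G_\d$ subgroup $K_A$.

Given a finite partition $B_1,\dots,B_n$ of $A$, assign to $B_i$ the mass
$$
\varphi(B_1\cup\dots\cup B_i)-\varphi(B_1\cup\dots\cup B_{i-1}).
$$
This defines a measure of total mass $\varphi(A)$ on the algebra generated by
the partition. By the monotonicity of the increments \eqref{e:incr}, it is
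dominated by $\varphi$. By compactness there is a finitely additive measure
$m\le\varphi$ on $P(A)$ with $m(A)=\varphi(A)$. It is $\sigma$-additive and
vanishes on points, because it is dominated by $\varphi$. Since $\tau$ is not
real-valued measurable, $m=0$.
\end{proof}

\begin{theorem}
\label{t:unitary}
A locally compact group $G$ has a discontinuous sequentially continuous unitary
representation if and only if its local weight $\tau$ is real-valued
measurable.
\end{theorem}

\begin{proof}
Suppose $\tau$ is not real-valued measurable. Let $\pi$ be a sequentially
continuous unitary representation of $G$, and let $\xi$ be a vector. Choose a
compact $G_\d$ subgroup $K_1$ of $G$ \cite[Theorem~8.7]{HR}. Its weight is not
real-valued measurable. Let $C$ be the component of $e$ in $K_1$. By
Proposition~\ref{p:fixed}, $\xi$ is fixed by a $G_\d$ subgroup of $C$. This
subgroup contains $C\cap K_2$ for some closed normal $G_\d$ subgroup $K_2$ of
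$K_1$.

The group $K_2/(C\cap K_2)$ embeds in $K_1/C$, so it is zero-dimensional. It
acts on the space of $(C\cap K_2)$-fixed vectors, and this representation is
sequentially continuous by (U2). By Proposition~\ref{p:fixed} again, $\xi$ is
fixed by a closed $G_\d$ subgroup $K_3$ of $K_2$. Then $K_3$ is a compact
$G_\d$ subgroup of $G$, so the space $G/K_3$ is first countable. The map
$gK_3\mapsto\pi(g)\xi$ is sequentially continuous by (U2), and hence
continuous. Thus $\pi$ is continuous.

Conversely, let $\nu$ be a probability on $P(\tau)$ that vanishes on points. By
(U1) and a translation there is a topological embedding $h:2^\tau\to G$ with
$h(0)=e$. For $a\in\tau$ the compact set $h(\{x:x(a)=1\})$ misses $e$. Choose a
continuous positive definite function $\psi_a$ that vanishes on this set and
has $\psi_a(e)=1$. For example, take the coefficient of the regular
representation at a unit vector with sufficiently small support. The function
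$$
\psi(g)=\int\psi_a(g)\,d\nu(a)
$$
is positive definite, and by dominated convergence it is sequentially
continuous. So are its two-sided translates. Hence the cyclic unitary
representation associated with $\psi$ is sequentially continuous.

If $x\in2^\tau$ has only finitely many zero coordinates, then $\psi(h(x))=0$.
Such points are dense in $2^\tau$, while $\psi(h(0))=1$. Thus $\psi$ is
discontinuous, and so is the representation.
\end{proof}

Corollaries~\ref{c:d} and~\ref{c:dc} now give an automatic continuity theorem
in ZFC, and a condition under which Varopoulos' theorem \cite{V} extends from
locally compact targets to unitary groups.

\begin{corollary}
Every sequentially continuous unitary representation of a locally compact
group of local weight $\le\fd$ is continuous. If $\fd=\fc$, the same holds
whenever the local weight is not Ulam-measurable. \qed
\end{corollary}

For homomorphisms to arbitrary topological groups one would need (D) for
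$g$-sequential cardinals, which are the same as sequential cardinals
\cite[Theorem~6.2]{BGJ}. Our proof does not apply to them, since
Proposition~\ref{p:fubini} relies on the additivity of $\mu$.

\begin{question}
Is every $g$-sequential cardinal greater than $\fd$?
\end{question}

\end{document}
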